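\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\m}{\mathfrak m}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Explicit lower bounds for real moments of the zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the $2k$-th moment of the Riemann zeta function is asymptotically at least half of the Keating--Snaith prediction for every real $0<k\le 5/2$, and at least an explicit fraction of it for $k\le4$. We also extend Soundararajan's lower bound from integers to all real $k\ge2$. The main tool is complex interpolation in the exponent, applied to Dirichlet polynomials indexed by rational numbers.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Keating and Snaith \cite{KS} conjectured that for every $k>0$
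\[
M_k(T)=\int_0^T|\zeta(\tfrac12+it)|^{2k}\,dt\sim a_kg_kT(\log T)^{k^2},
\]
where, with $G$ the Barnes function,
\[
a_k=\prod_p\Big(1-\frac1p\Big)^{k^2}\sum_{h\ge0}\frac{d_k(p^h)^2}{p^h},
\qquad g_k=\frac{G(k+1)^2}{G(2k+1)}.
\]
Only the cases $k=1,2$ are known. Put
\[
\m(k)=\liminf_{T\to\infty}\frac{M_k(T)}{a_kT(\log T)^{k^2}}.
\]
Ramachandra \cite{Ra} proved that $\m(k)>0$ when $2k$ is an integer, and Heath-Brown \cite{HB} did so for rational $k$. Radziwi\l\l\ and Soundararajan \cite{RS} reached irrational exponents, showing that $a_k\m(k)\ge e^{-30k^4}$ for all $k>1$. Heap and Soundararajan \cite{HS} proved that $\m(k)>0$ for all $k>0$, with a much better dependence on $k$ but with unspecified absolute constants. Another proof is in \cite{AC}.

Bounds of a realistic numerical size have required either the Riemann Hypothesis or an integer exponent. On RH, Conrey and Ghosh \cite{CG} obtained $\m(k)\ge1/\Gamma(k^2+1)$ for all $k>0$. For integers this holds unconditionally \cite{BR}, and Soundararajan \cite{So} doubled it for integers $k\ge2$. Durkan and Page \cite{DP} have better constants at several integers up to $11$, and Wang \cite{Wa} has shown that $\m(3)>0.995\,g_3$.

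In this paper we give unconditional bounds, valid for real $k$, which are within a small factor of the conjecture.

\begin{theorem}\label{t1}
For real $k$ we have
\[
\frac{\m(k)}{g_k}\ge
\begin{cases}
2/3&\text{if }1\le k\le2,\\
1/2&\text{if }0<k\le5/2,\\
1/3&\text{if }0<k\le3,\\
1/45&\text{if }0<k\le4.
\end{cases}
\]
Moreover $\m(k)/g_k\ge1-o(1)$ as $k\to1$, and as $k$ decreases to $2$.
\end{theorem}

Our second result carries Soundararajan's bound to the whole half-line.

\begin{theorem}\label{t2}
For every real $k\ge2$ we have, as $T\to\infty$,
\[
M_k(T)\ge(2+o(1))\,T\sum_{n\le T}\frac{d_k(n)^2}{n};
\]
equivalently, $\m(k)\ge2/\Gamma(k^2+1)$. The factor $2$ may also be replaced by $2^{k^2/2}k^{-C}$, with $C$ an absolute constant.
\end{theorem}

The factor $2$ is exact at $k=2$. At $k=3,5,6$ the results of \cite{DP,Wa} are stronger than ours. On the other hand, at $k=8$ our proof gives a factor larger than $7\cdot10^7$, where \cite{DP} has $139.25\ldots$. We do not reach the conjectured inequality $\m(k)\ge g_k$; see Section 7.

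For Theorem \ref{t1} we bound twisted fractional moments by interpolating between the weights $1$ and $|\zeta|^2$, in the manner of Hirschman \cite{Hi} and Stein and Weiss \cite{SW}. A different interpolation between twisted moments underlies \cite{HRS,HS}, and complex interpolation is applied to character sums in \cite{CS}. Polynomials indexed by reduced fractions also occur in \cite{DPC}, and the use of both halves of Hardy's function comes from \cite{So}. For Theorem \ref{t2} we combine our polynomials with the Sylvester sequences of \cite{RS}.

\section{Proof of Theorem 1}

\noindent Let $\Phi$ be a smooth probability density supported in $[1,2]$. Write $L=\log T$, $\zeta=\zeta(\frac12+it)$, and
\[
\av{F}=\frac1T\int F(t)\Phi(t/T)\,dt.
\]
A bound $\av{|\zeta|^{2k}}\ge(c+o(1))a_kL^{k^2}$ for all such $\Phi$ gives $\m(k)\ge c$, by summing over dyadic intervals. Let $Z=e^{i\vartheta(t)}\zeta$ be Hardy's real function. Throughout, $r=a/b$ is a positive rational in lowest terms, $\psi=\Gamma'/\Gamma$, and $\eta>0$ is arbitrarily small.

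For complex $\alpha,\beta$ and a prime $p$, expand on the circle $|X|=1$
\[
\Big(1-\frac1p\Big)^{\alpha\beta}\Big(1-\frac X{\sqrt p}\Big)^{-\alpha}\Big(1-\frac{\overline X}{\sqrt p}\Big)^{-\beta}=\sum_{h\in\mathbb Z}\phi_p(h)X^h.
\]
Then
\begin{equation}\label{local}
\begin{gathered}
\phi_p(0)=1+O(p^{-2}),\\
\phi_p(1)=\frac{\alpha}{\sqrt p}+O(p^{-3/2}),\qquad
\phi_p(-1)=\frac{\beta}{\sqrt p}+O(p^{-3/2}).
\end{gathered}
\end{equation}
With $M=2+|\alpha|+|\beta|$ we also have $|\phi_p(h)|\le d_M(p^{|h|})p^{-|h|/2}e^{O(M^2/p)}$. Hence
\[
e_{\alpha,\beta}(r)=L^{\alpha\beta}\prod_p\phi_p(v_p(r))
\]
is entire in $\alpha,\beta$, is non-negative when $\alpha,\beta\ge0$, and satisfies
\begin{equation}\label{size}
|e_{\alpha,\beta}(r)|\le\exp(M^{O_\eta(1)})\,L^{\Re(\alpha\beta)}(ab)^{-1/2+\eta}.
\end{equation}
For example, $e_{\alpha,0}$ is supported on integers, with $e_{\alpha,0}(a)=d_\alpha(a)/\sqrt a$, and $e_{1,1}(r)=L/\sqrt{ab}$.

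Fix $0<k\le4$. Set
\[
n=\lceil k\rceil,\quad x=k-n+1,\quad m=\max(1-k,0),\quad\sigma=\max(k-1,0),
\]
and let $\nu\in\{0,1\}$ have the parity of $n$. Put $\theta=\frac12$ if $n\le3$ and $\theta=\frac14$ if $n=4$. For small $\eps>0$ let $\varphi$ be the standard bump function of mass one on $[\theta-2\eps,\theta-\eps]$. Its transform $\hat\varphi(s)=\int\varphi(v)e^{vs}dv$ is $O(e^{-c_\eps\sqrt{|s|}})$ on $\Re s=1$. Define
\begin{equation}\label{profile}
f(u)=\int\frac{(v-u)_+^m}{\Gamma(m+1)}\varphi(v)\,dv=\frac1{2\pi i}\int_{(1)}\hat\varphi(s)e^{-su}\frac{ds}{s^{m+1}},
\end{equation}
where $(v-u)_+^0$ is the indicator of $v>u$. Let
\[
F_{\alpha,\beta}(t)=\sum_re_{\alpha,\beta}(r)\,r^{-it}\times
\begin{cases}
f(\log(ab)/L)&\text{if }n\le3,\\
f(\log a/L)f(\log b/L)&\text{if }n=4.
\end{cases}
\]
This is a model for $\zeta^\alpha\overline\zeta^{\,\beta}$ supported on $ab\le T^{1/2-\eps}$, and $\overline{F_{\alpha,\beta}}=F_{\bar\beta,\bar\alpha}$. Finally, with $\alpha=(z+\nu)/2$ and $\beta=(z-\nu)/2$, put
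\[
P_z=
\begin{cases}
F_{\alpha,\beta}&\text{if }\nu=0,\\
e^{i\vartheta}F_{\alpha,\beta}+e^{-i\vartheta}F_{\beta,\alpha}&\text{if }\nu=1.
\end{cases}
\]
Thus $P_z$ is entire in $z$, and imitates $(\operatorname{sgn}Z)^n|Z|^z$.

Take $z_0=2k-n=k-1+x$. Cauchy's inequality gives
\begin{equation}\label{CS}
\av{Z^nP_{z_0}}^2\le\av{|Z|^{2k}}\,\av{|Z|^{2(k-z_0)}|P_{z_0}|^2}.
\end{equation}
We evaluate the left side directly, and the last factor after moving $z_0$ to either edge of the strip $k-1\le\Re z\le k$. Write
\[
[F]=\lim_{\eps\to0}\lim_{T\to\infty}\frac{\av F}{a_kL^{k^2}}.
\]

\begin{lemma}\label{l1}
We have $[Z^nP_{z_0}]\ge N$, where for $n=1,2,3,4$ respectively
\[
N=1,\qquad\frac{4^{-x}(1+x)}{\Gamma(2+2x)},\qquad
\frac{4x^2+11x+8}{2^{2+3x}\,\Gamma(5+3x)},\qquad
\frac{16^{-2-2x}}{32\,\Gamma(3+2x)^2}.
\]
\end{lemma}

\begin{lemma}\label{l2}
For real $y$ we have $[\,|ZP_{k-1+iy}|^2]\le U(y)$ and $[\,|P_{k+iy}|^2]=V(y)$, with $U,V$ as follows. Take $z=k-1+iy$ in $U$ and $z=k+iy$ in $V$. If $n\le3$, then with $c=(|z|^2+\nu)/2$,
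\begin{align*}
U(y)&=\frac{(1+\nu)\,\Gamma(2\sigma+1)\,2^{-2\sigma-c}\,Q}{|\Gamma(\sigma+2+iy)|^2\,\Gamma(2\sigma+c+2)},\\
Q&=c\big((\sigma+1)^2+y^2\big)+(2\sigma+1)(\sigma+1)(m+1+\nu),\\
V(y)&=\frac{(1+\nu)\,\Gamma(2m+1)\,2^{-2m-c}}{\Gamma(m+1)^2\,\Gamma(2m+c+1)}.
\end{align*}
If $n=4$, then with $c=|z|^2/4$,
\[
U(y)=\Big(\frac{\Gamma(k)\,4^{1-k-c}}{|\Gamma(1+z/2)|^2\,\Gamma(k+c)}\Big)^2,
\qquad V(y)=\Big(\frac{4^{-c}}{\Gamma(1+c)}\Big)^2.
\]
The two normalized means are at most $\exp(C(1+|y|)^C)$. This holds uniformly in large $T$ for fixed $\eps$, and uniformly in $\eps$ after letting $T\to\infty$.
\end{lemma}

The map $z\mapsto|Z|^{k-z}P_z$ takes values in $L^2(\Phi(t/T)dt/T)$. It is continuous on the closed strip and holomorphic inside. The logarithm of its norm is therefore subharmonic, and by \eqref{size} it is bounded above by a polynomial in $|z|$. So it is majorized by its Poisson integral; this is Hirschman's form of the three lines theorem.

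Let $\mu_0$ and $\mu_1$ be the harmonic measures of the left and right edges, seen from $z_0$. They decay exponentially in $y$. (For $x=1$ they reduce to a point mass at $z_0$.) From \eqref{CS}, the two lemmas, and Fatou's lemma applied to each limit in turn, we obtain
\begin{equation}\label{main}
\log\m(k)\ge2\log N-\int\log U\,d\mu_0-\int\log V\,d\mu_1.
\end{equation}
What remains is calculus.

\begin{lemma}\label{l3}
The right side of \eqref{main} is at least
\[
(1-x)\log c_0+x\log c_1+x(1-x)E(x),
\]
and $\log g_k\le(1-x)\log g_{n-1}+x\log g_n+x(1-x)E_0$. Here $g_0=1$ and
\[
\begin{array}{c|c|c|c|c|c}
n&c_0&c_1&E(x)&E_0&1/g_n\\\hline
1&1/2&1&0&0.846&1\\
2&1&1/18&0.097+2.141x-0.261x^2&1.873&12\\
3&1/12&\frac{529}{1568}g_3&1.68+0.56x&2.358&8640\\
4&(3/512)^2&196608^{-2}&3.2&2.681&870912000
\end{array}
\]
Also $g_k\le2^k$ for $0\le k\le1$.
\end{lemma}

For $n=1$ this gives $\m(k)\ge2^{k-1}\ge g_k/2$.

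For $n=2$ the cubic $x(E(x)-E_0)$ has minimum $-0.389\ldots$ on $[0,1]$, which exceeds $\log\frac23$. Since $c_0=g_1$ and $c_1=\frac23g_2$, we get $\m(k)\ge\frac23g_k$.

For $n=3$ we have $x(E(x)-E_0)\ge-0.21$, so that
\[
\log(\m(k)/g_k)\ge-1.087x-0.21(1-x).
\]
This always exceeds $-\log3$, and it exceeds $-\log2$ when $x\le\frac12$.

For $n=4$ we have $E>E_0$ and $c_0/g_3>c_1/g_4>1/45$.

The last assertion of the theorem follows by letting $x\to1$ for $n=1$, and $x\to0$ for $n=2,3$. This proves Theorem \ref{t1}.

\section{Proof of Lemma 2}

\noindent We use two standard mean values. For an integer $\ell\ge0$, any $A>0$, and $b\le T^{1-\eta}$,
\begin{equation}\label{mv1}
\av{\zeta^\ell r^{-it}}=e_{\ell,0}(1/r)+O(T^{-A}).
\end{equation}
To see this, replace $\zeta$ by $\sum h^{-1/2-it}e^{-h/T^B}$ with $B$ large, and note that $|\log(ha/b)|\ge1/(2b)$ unless $ha=b$.

For $ab\le T^{1-\eta}$, and a constant $c_\Phi$,
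\begin{equation}\label{mv2}
\av{|\zeta|^2r^{-it}}=e_{1,1}(1/r)\Big(1-\frac{\log ab}L+\frac{c_\Phi}L\Big)+O(T^{-1/2}).
\end{equation}
This comes from the approximate functional equation (see \cite{BCR})
\[
|\zeta|^2=2\sum_{h,l}\frac{(h/l)^{-it}}{\sqrt{hl}}\,W\Big(\frac{2\pi hl}t\Big)+O(T^{-1/2}),
\]
where $W(\xi)=\frac1{2\pi i}\int_{(1)}e^{w^2}\xi^{-w}dw/w$. Indeed only $hlab\le T^{2-\eta/2}$ matters, so the terms with $ha\ne lb$ are negligible. The others sum to $(ab)^{-1/2}(\log(t/2\pi ab)+2\gamma)+O(T^{-A})$.

One lemma covers all the resulting diagonal sums.

\begin{lemma}\label{l4}
Let $k>0$, and let $(\alpha_j,\beta_j)$, $1\le j\le J$, be complex pairs with $\sum\alpha_j=\sum\beta_j=k$. Let $s_j,s_j'$ have real parts at least $-\frac14$, with $\Re(s_j+s_l')\ge\frac12$ whenever $j\ne l$ and $\alpha_j\beta_l\ne0$. Then, writing $r_j=a^{(j)}/b^{(j)}$ in lowest terms,
\[
\frac1{a_kL^{k^2}}\sum_{r_1\cdots r_J=1}\ \prod_j\frac{e_{\alpha_j,\beta_j}(r_j)}{(a^{(j)})^{s_j/L}(b^{(j)})^{s_j'/L}}
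\longrightarrow\prod_{j\ne l}(s_j+s_l')^{-\alpha_j\beta_l}
\]
locally uniformly as $L\to\infty$. With $M=2+\sum(|\alpha_j|+|\beta_j|)$, the left side is at most $\exp(M^{O(1)})(2+|\mathbf s|)^{O(M^2)}$ in modulus.
\end{lemma}

\begin{proof}
The sum is an Euler product. By \eqref{local} it equals
\begin{equation}\label{euler}
L^{\sum\alpha_j\beta_j}\,\mathcal A(\mathbf s/L)\prod_{j\ne l}\zeta\Big(1+\frac{s_j+s_l'}L\Big)^{\alpha_j\beta_l}.
\end{equation}
Here $\mathcal A$ is an Euler product which converges absolutely, and is at most $\exp(M^{O(1)})$, when its arguments have real parts above $-1/10$. At the origin its factor at $p$ is $(1-1/p)^{k^2}$ times the mean of $|1-X/\sqrt p|^{-2k}$ over the circle. Hence $\mathcal A(0)=a_k$, and the limit follows. For the bound, note that when $\Re s\ge\frac12$,
\[
|\log\zeta(1+s/L)-\log L|\le\sum_p\frac{|p^{-s/L}-p^{-1/L}|}p+O(1)\ll\log(2+|s|).\qedhere
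\]
\end{proof}

To evaluate a mean, we apply \eqref{mv1} or \eqref{mv2}, insert \eqref{profile} for each $f$, and use Lemma \ref{l4} with dominated convergence. In the case of \eqref{mv2} we attach the variables $(\xi,\xi)$ to the pair $(1,1)$, and apply $1+\partial_\xi$ at $\xi=0$. The limit of the normalized mean as $T\to\infty$ is then the integral of an explicit function against $\hat\varphi(s)s^{-m-1}ds/2\pi i$ in each variable. We call this function the \emph{symbol} of the mean.

By \eqref{size}, the absolute values of the coefficients of $F_{\alpha,\beta}$ sum to at most $\exp(M^{O_\eps(1)})T^{1/4-\eps/3}$. So the errors in \eqref{mv1} and \eqref{mv2} contribute a negative power of $T$. Together with the bound in Lemma \ref{l4} and the decay of $\hat\varphi$, this also gives the asserted domination for fixed $\eps$.

Let $A=m+w$ and $A'=m+w'$ have non-negative real parts, and let $c>0$. As $\eps\to0$, symbols are evaluated by the rules
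\begin{align}
s^{-w}&\mapsto\frac{\theta^A}{\Gamma(A+1)},\label{rule1}\\
s^{-w}s'^{-w'}(s+s')^{-c}&\mapsto\frac{\Gamma(A+A'+1)\,\theta^{A+A'+c}}{\Gamma(A+1)\Gamma(A'+1)\Gamma(A+A'+c+1)}.\label{rule2}
\end{align}
The first is \eqref{profile} with $A$ in place of $m$. For the second, insert
\[
(s+s')^{-c}=\frac1{\Gamma(c)}\int_0^\infty e^{-(s+s')u}u^{c-1}du,
\]
use \eqref{profile} twice, and pass by bounded convergence to a beta integral. Before this passage the modulus is at most $1/|\Gamma(A+1)\Gamma(A'+1)\Gamma(c+1)|$. For the symbols below, this gives the domination uniformly in $\eps$.

Suppose that $n\le3$, so that $c=|\alpha|^2+|\beta|^2$. On $\Re z=k$, both $|F_{\alpha,\beta}|^2$ and $|F_{\beta,\alpha}|^2$ have symbol $(s+s')^{-c}$. When $\nu=1$ the cross terms in $|P_z|^2$ are negligible by repeated integration by parts, because $2\vartheta'(t)=L+O(1)$ while their frequencies satisfy $|\log r|\le(1-2\eps)L$. Now \eqref{rule2} gives $V(y)$.

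On $\Re z=k-1$, both $|\zeta F_{\alpha,\beta}|^2$ and $|\zeta F_{\beta,\alpha}|^2$ have symbol
\[
s^{-z}s'^{-\bar z}(s+s')^{-c}\Big(1-\frac zs-\frac{\bar z}{s'}\Big).
\]
When $\nu=1$ the cross terms in $|ZP_z|^2$ equal $2\Re(\zeta^2F_{\beta,\alpha}F_{\bar\beta,\bar\alpha})$. By \eqref{mv1}, the product in parentheses has symbol $s^{-z-1}s'^{-\bar z-1}(s+s')^{1-c}$. So in both cases $|ZP_z|^2$ has symbol
\[
(1+\nu)\,s^{-z}s'^{-\bar z}(s+s')^{-c}\Big(1-\frac{z-\nu}s-\frac{\bar z-\nu}{s'}\Big).
\]
With $A=m+z=\sigma+iy$, rule \eqref{rule2} turns this into
\[
\frac{(1+\nu)\Gamma(2\sigma+1)2^{-2\sigma-c}}{|\Gamma(A+1)|^2\Gamma(2\sigma+c+2)}
\Big(2\sigma+c+1-(2\sigma+1)\Re\frac{z-\nu}{A+1}\Big).
\]
This equals $U(y)$, since $z-\nu=A+1-(m+1+\nu)$.

If $n=4$, each polynomial carries two variables, and $c=|\alpha|^2$. The symbols on the right and left edges are respectively $\prod_{j=1}^2(s_j+s_j')^{-c}$ and
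\[
\Big(1-\sum_{j=1}^2\Big(\frac\alpha{s_j}+\frac{\bar\alpha}{s_j'}\Big)\Big)\prod_{j=1}^2s_j^{-\alpha}s_j'^{-\bar\alpha}(s_j+s_j')^{-c}.
\]
They give $V(y)$ and $U(y)\big(1-\frac k{k+c}\Re\frac z{z+2}\big)\le U(y)$. This completes the proof.

\section{Proof of Lemma 1}

\noindent Here $z=z_0$ is real. For $n=1$ we have $ZP_z=2\Re(\zeta F_{k-1,k})$. Its symbol is $2s^{-k}$, and \eqref{rule1} gives $1$. For $n=2$ the symbol of $|\zeta|^2P_z$ is $s^{-z}(1-z/s)$ with $z=2x$, which gives the stated value.

\subsection*{The case $n=3$}
Now $Z^3P_z=2\Re(\zeta|\zeta|^2F_{\beta,\alpha})$, with $\alpha=1+x$ and $\beta=x$. Let $H$ be the Laplace transform of an even smooth probability density on $[-\eps/2,\eps/2]$, and put
\[
D_X=\sum_hh^{-1/2-it}\,\frac1{2\pi i}\int_{(1)}\Big(\frac Xh\Big)^{w/L}H(w)\frac{dw}w.
\]
This sum is supported on $h\le XT^{\eps/2}$. The usual contour shift, with the functional equation and Stirling's formula, gives
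\[
\zeta=D_X+e^{-2i\vartheta}\overline{D_Y}+O(T^{-1/2}),\qquad X=\sqrt T,\quad Y=\frac t{2\pi X}.
\]
The error contributes $O(T^{-1/4})$ to our mean.

We apply \eqref{mv2} to $|\zeta|^2D_XF_{\beta,\alpha}$ and \eqref{mv1} to $\zeta^2\overline{D_Y}F_{\beta,\alpha}$. In both, the twists have $ab\le T^{1-\eps/2}$, and their coefficients have absolute sum $O(T^{1/2-\eps/5})$. The weights in $D_Y$ depend on $t$, but their $j$-th derivatives are $O(T^{-j})$, so the proof of \eqref{mv1} is unchanged. On the diagonal this dependence only inserts a factor $(t/2\pi T)^{w/L}\to1$. Hence $\zeta|\zeta|^2F_{\beta,\alpha}$ has symbol
\[
\frac1{2\pi i}\int_{(1)}\bigg(\frac{1-1/w-z/s}{w\,s^z(s+w)^\alpha}+\frac1{w^2s^{2\alpha}(s+w)^\beta}\bigg)e^{w/2}H(w)\frac{dw}w.
\]

This integral may be replaced by its residue at $w=0$. Indeed, write $(s+w)^{-\alpha}$ and $(s+w)^{-\beta}$ as Laplace integrals in $u$, as before. The $s$-integral against $\hat\varphi(s)/s$ vanishes for $u>\frac12-\eps$. For smaller $u$ we may move the $w$-contour to $-\infty$.

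With $p=\frac12-\alpha/s$ and $q=\frac12-\beta/s$, the residue is
\[
s^{-z-\alpha}\Big((p+q)p-\frac{p^2+\alpha s^{-2}}2+\frac{q^2+\beta s^{-2}}2\Big)
=\frac{s^{-2-3x}}2\Big(\Big(1-\frac zs\Big)^2-\frac1{s^2}\Big).
\]
Doubling this and using \eqref{rule1}, with $z=1+2x$, gives $N$.

\subsection*{The case $n=4$}
We use the twisted fourth moment of Bettin, Bui, Li and Radziwi\l\l\ \cite[Theorem 1.1]{BBLR}, which may be stated as follows. For bounded complex $\xi_1,\dots,\xi_4$ and a two-element set $S\subset\{1,2,3,4\}$, put
\[
\mathcal Z_S=\prod_{j\notin S}\zeta(\tfrac12+it+\xi_j/L)\prod_{l\in S}\zeta(\tfrac12-it-\xi_l/L).
\]
Let $A,B$ be polynomials of the form $\sum_{h\le T^{1/4-\eps}}c(h)h^{-1/2-it}$, with $c(h)\ll h^\eta$ for all $\eta>0$. Then
\[
\av{\mathcal Z_{\{3,4\}}A\overline B}=\sum_S\av{(t/2\pi)^{(\xi_3+\xi_4-\sum_{l\in S}\xi_l)/L}}\,\mathcal D_S+O(T^{-\eps/2}).
\]
Here $\mathcal D_S$ is the sum of the diagonal terms in $\mathcal Z_SA\overline B$, continued meromorphically in the shifts.

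We have $\alpha=\beta=z/2\in(1,2]$. Writing $e=e_{\alpha,\alpha}$, we have $e(a/b)=e(a)e(b)/e(1)$. M\"obius inversion of the condition $(a,b)=1$ expresses $P_z$ as a sum over $d\le T^{1/4}$ of admissible products $A\overline B$, with weights $O(T^\eta/d)$. The theorem therefore applies with $P_z$ in place of $A\overline B$.

Take $|\xi_j|=j/20$. Formula \eqref{euler} supplies the continuation of $\mathcal D_S$, and shows that $\mathcal Z_{\{3,4\}}P_z$ has symbol
\[
e^{\xi_3+\xi_4}\Big(\frac s{s'}\Big)^{2\alpha}\prod_{j=1}^4(s+\xi_j)^{-\alpha}
\sum_S\frac{\prod_{l\in S}Y(\xi_l)}{\prod_{j\notin S,\,l\in S}(\xi_j-\xi_l)},
\]
uniformly on this torus, where now $Y(\xi)=e^{-\xi}(1+\xi/s)^\alpha(1-\xi/s')^{-\alpha}$. The sum over $S$ equals
\[
-\frac1{2(2\pi i)^2}\oint\!\!\oint\frac{Y(w)Y(w')(w-w')^2}{\prod_j(w-\xi_j)(w'-\xi_j)}\,dw\,dw',
\]
taken over $|w|=|w'|=\frac12$. It is thus holomorphic in the shifts. At the origin it equals $Y_2^2-Y_1Y_3$, in terms of the Taylor coefficients of $Y$. Averaging over the torus, we find that $Z^4P_z$ has symbol
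\[
\tfrac1{12}(ss')^{-z}(p_1^4+3p_2^2-4p_1p_3),
\]
where
\[
p_1=\frac\alpha s+\frac\alpha{s'}-1,\qquad p_2=\frac\alpha{s'^2}-\frac\alpha{s^2},\qquad p_3=\frac\alpha{s^3}+\frac\alpha{s'^3}.
\]

By \eqref{rule1}, its value is $\frac1{12}16^{-z}\Gamma(z+1)^{-2}$ times the result of substituting $t_j=4^{-j}/((z+1)\cdots(z+j))$ for $s^{-j}$ and $s'^{-j}$ in the expanded polynomial. Put $\rho=\alpha t_1\le\frac1{10}$. We have $t_2\ge\frac34t_1^2$ and $t_{j+1}\le t_1t_j$. So the three terms contribute at least
\[
1-8\rho+21\rho^2-32\rho^3\ge0.378,\qquad-6\rho^4,\qquad8\alpha t_3(1-2\rho)\ge0.
\]
Their sum exceeds $3/8$, and the lemma follows.

\section{Proof of Lemma 3}

\noindent We first remove the integrals over $y$. Testing the harmonic measure on the real parts of cubic polynomials shows that $\mu_0$ and $\mu_1$ have masses $1-x$ and $x$, and that
\[
\int y^2d\mu_0=\tfrac13x(1-x)(2-x),\qquad\int y^2d\mu_1=\tfrac13x(1-x)(1+x).
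\]
For $w\ge1$ and $h\ge0$ we have
\[
\Gamma(w+h)\ge\Gamma(w)(w-\tfrac12)^h,\qquad|\Gamma(w+iy)|^{-2}\le\Gamma(w)^{-2}e^{\psi'(w)y^2}.
\]
Also $Q=Q_0+Q_1y^2+y^4/2$ is at most $Q_0e^{\kappa y^2}$ whenever $\kappa\ge\max(Q_1/Q_0,Q_0^{-1/2})$. We may take $\kappa=\sqrt{2/5}$, $1/k$, $1/4$ for $n=1,2,3$. It follows that
\[
U(y)\le U(0)e^{\kappa_0y^2},\qquad V(y)\le V(0)e^{-\kappa_1y^2}
\]
for $n\le3$, provided that
\[
\kappa_0\ge\psi'(\sigma+2)+\kappa-\tfrac12\log(4\sigma+2c+3),\qquad\kappa_1\le\tfrac12\log(4m+2c+1).
\]
Here $c$ is taken at $y=0$ on the relevant edge. For $n=4$ it suffices that $\kappa_0\ge\frac12\psi'(2)-\frac12\log14$ and $\kappa_1\le\frac12\log11$. Admissible values are in the table below. For $n=2$ they are obtained from chords, the two expressions being convex and concave in $k$ respectively.

Next we treat the dependence on $x$. For a function $h$ on $[0,1]$ define $h^*$ by
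\[
h(x)=(1-x)h(0)+xh(1)+x(1-x)h^*(x).
\]
Then $h^*(x)=-\iint h''(t_1x+t_2)\,dt_1dt_2$, over $t_1,t_2\ge0$ with $t_1+t_2\le1$. So $h^*\le0$ when $h$ is convex. When $-h''$ is monotone, $h^*$ is monotone in the same sense, with extreme values
\begin{equation}\label{ends}
h^*(0)=h'(0)-h(1)+h(0),\qquad h^*(1)=h(1)-h(0)-h'(1).
\end{equation}
Regard $u=\log U(0)$ and $v=\log V(0)$ as functions of $x$, and put $\Delta=v(1)-v(0)-u(1)+u(0)$. The numbers $c_0$ and $c_1$ are the values of $N^2e^{-u}$ at $x=0$ and of $N^2e^{-v}$ at $x=1$. The first assertion of the lemma therefore holds for any $E(x)$ not exceeding
\begin{equation}\label{E}
\Delta+2(\log N)^*-(1-x)u^*-xv^*+\tfrac13\big((1+x)\kappa_1-(2-x)\kappa_0\big).
\end{equation}

For $n=3$ we may discard the log-concave factor $4x^2+11x+8$ when bounding $(\log N)^*$ from below. After this, $-(\log N)''$ is non-increasing in every case, so the minimum of $(\log N)^*$ is at $x=1$.

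When bounding $u^*$ and $v^*$ from above, we may discard log-convex factors. By the duplication formula, $\Gamma(2w+1)/\Gamma(w+1)^2$ is log-convex. For $n\le3$,
\[
U(0)=\frac{1+\nu}2\,\frac{\Gamma(2\sigma+3)}{\Gamma(\sigma+2)^2}\,\frac{2^{-2\sigma-c}\,q}{\Gamma(2\sigma+c+2)},
\qquad q=m+1+\nu+\frac{c(\sigma+1)}{2\sigma+1}.
\]
The factor $q$ is also log-convex, that is, $q'^2\le qq''$. For $n=1$ it equals $2+(2-k)^2/2$. For $n=2$ we have $q\ge1$, $|q'|\le\frac58$ and $q''\ge\frac12$. For $n=3$ we have $q\ge\frac83$, $|q'|\le\frac98$ and $q''\ge\frac12$.

What is left of $U(0)$ and $V(0)$ is a constant multiple of $2^{-w}/\Gamma(w)$, or of $(4^{-w}/\Gamma(w))^2$ when $n=4$. The values of $w$ are
\[
\begin{array}{c|cccc}
n&1&2&3&4\\\hline
U&\frac{5+(1-k)^2}2&\frac{(k+1)^2}2&\frac{1+(k+1)^2}2&\frac{(k+1)^2}4\\[3pt]
V&\frac{3+(2-k)^2}2&\frac{2+k^2}2&\frac{3+k^2}2&\frac{4+k^2}4
\end{array}
\]
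In each case $w\ge\frac32$, and $w$ is a constant $w_0\ge0$ plus a square. The second derivative of $\log\Gamma(w)$ with respect to $k$ is a positive multiple of $\psi(w)+2(w-w_0)\psi'(w)$. This increases with $w$. Indeed the standard bounds
\[
\psi'(w)\ge\frac1w+\frac1{2w^2},\qquad|\psi''(w)|\le\frac1{w^2}+\frac1{w^3}+\frac1{2w^4}
\]
give $3\psi'(w)+2w\psi''(w)>0$ for $w\ge\frac32$. So $u^*$ and $v^*$ are bounded by applying \eqref{ends} to the remaining factor, at $x=0$ if $n=1$ and at $x=1$ otherwise. For instance, when $n=2$,
\[
u^*\le3\big(\log2+\psi(\tfrac92)\big)-\tfrac52\log2-\log\Gamma(\tfrac92)=2.0594\ldots.
\]
The results are
\[
\begin{array}{c|c|c|c|c|c|c}
n&\Delta\ge&2(\log N)^*\ge&u^*\le&v^*\le&\kappa_0&\kappa_1\\\hline
1&1.26&0&0.87&1.36&0.59&0.54\\
2&0.946&1.827&2.060&1.379&1.096-1.24x&0.346+0.458x\\
3&2.00&1.39&2.30&1.88&-0.45&0.89\\
4&2.69&2.10&2.59&2.24&-0.99&1.19
\end{array}
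\]
Substitution in \eqref{E} gives the stated $E(x)$.

Finally let $\mathcal G(k)=\log g_k$. The standard formulae for the Barnes function give
\begin{align*}
\mathcal G'(k)&=2k\big(1+\psi(k+1)-2\psi(2k+1)\big),\\
\mathcal G'''(k)&=\sum_{j\ge1}\big(8\psi''(j+2k)-2\psi''(j+k)\big).
\end{align*}
Each term of the series is negative, because $\psi''$ increases and $8\psi''(2w)=\psi''(w)+\psi''(w+\frac12)$. So $\mathcal G^*$ is largest at $x=1$, and \eqref{ends} gives $E_0$.

Since $\mathcal G(0)=\mathcal G'(0)=0$ and $\mathcal G''(0)=2+2\gamma$, we also have $\mathcal G(k)\le(1+\gamma)k^2$. For $k\le1$ this yields
\[
\mathcal G(k)\le k\min\big(1.58k,\ 0.846(1-k)\big)\le k\log2,
\]
which completes the proof.

\section{Proof of Theorem 2}

\noindent As in Section 5, the second derivative of $\log\Gamma(k^2+1)$ increases for $k\ge2$, and it exceeds $6$ at $k=2$. Taylor's theorem at $k=2$ and $k=3$, combined with Lemma \ref{l3}, shows that $\log(\m(k)\Gamma(k^2+1))$ is at least
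\begin{align*}
&\log2+6.024x+3x^2-7.666x+1.68x(1-x)&&\text{if }k=2+x,\\
&2.52+13.51x+3x^2-14.10x+3.2x(1-x)&&\text{if }k=3+x.
\end{align*}
Both are at least $\log2$ for $0<x\le1$. The case $k=2$ is Ingham's theorem. So we may assume that $k\ge4$.

In this section $n$ is a summation variable and $L$ denotes $(1-\eps)\log T$, also in the definition of $e_{\alpha,\beta}$. Neither \eqref{mv1} nor Lemma \ref{l4} is affected. Put
\[
\ell=\lfloor k/2\rfloor,\quad\lambda=\ell/k,\quad\mu=1-\lambda,\quad\delta=k-\ell,\quad d=\delta^2.
\]
Following \cite{RS}, write $\mu=\sum_j1/q_j$ by the greedy algorithm; the sum may be finite. As $\frac12\le\mu<\frac23$, we have $q_1=2$, $q_2\ge7$, and $q_{j+1}>q_j(q_j-1)$. Set $w_j=k^2/q_j$ and
\[
\bar v=\mu\sum_j\frac{w_j}{q_j(w_j+1)},\qquad v_0=\Big(1+\frac2d\Big)\bar v,\qquad h(v)=(v_0-v)_+.
\]
Define
\[
A_j=\sum_{n\le e^{L/q_j}}\frac{d_{k/q_j}(n)}{n^{1/2+it}},\qquad
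B=\sum_{\substack{r=a/b\\a\le e^{\lambda L},\ b\le e^{\mu L}}}e_{\ell,\delta}(r)\,h\Big(\frac{\log b}L\Big)r^{-it}.
\]
For given $T$, all but finitely many $A_j$ equal $1$. With $\mathcal J=\av{\zeta^\ell\,\overline B\prod_j\overline{A_j}}$, H\"older's inequality gives
\begin{equation}\label{holder}
|\mathcal J|^2\le\av{|\zeta|^{2k}}^\lambda\,\av{|B|^2}\prod_j\av{|A_j|^{2q_j}}^{1/q_j}.
\end{equation}

By \eqref{mv1}, every mean here other than $\av{|\zeta|^{2k}}$ equals its diagonal up to a negligible error. All diagonal terms are non-negative. Thus Lemma \ref{l4}, with the continuity theorem for Laplace transforms of positive measures, evaluates these sums with finitely many sharp cutoffs.

Write $\Pi_0=\lambda^{\ell^2}/\Gamma(\ell^2+1)$ and $\Pi_j=q_j^{-w_j}/\Gamma(w_j+1)$. For $|B|^2$ the limiting Laplace transform, in the variables $\log a/L$ and $\log b/L$, is $s^{-\ell^2}s'^{-d}$. Hence
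\[
\av{|B|^2}\le(1+o(1))\,a_kL^{k^2}\,\Pi_0\,\frac{2v_0^{d+2}}{\Gamma(d+3)}.
\]
In the diagonal of $|A_j^{q_j}|^2$, bound one of the two coefficients by $d_k(n)$ and expand the other. The transform in the resulting $q_j$ variables is $\prod_ls_l^{-w_j}$. So for fixed $j$
\[
\av{|A_j|^{2q_j}}\le(1+o(1))\,a_kL^{k^2}\,\Pi_j^{q_j}.
\]
Bounding both coefficients by $d_k(n)$ gives $O(L^{k^2})$ uniformly in $j$, which suffices for the tail of the product in \eqref{holder}.

The diagonal of $\mathcal J$ is $\sum K(n_1n_2\cdots)\prod_jd_{k/q_j}(n_j)$, summed over $n_j\le e^{L/q_j}$, where
\[
K(n)=\frac1{\sqrt n}\sum_{\substack{r=a/b\\a\le e^{\lambda L}}}e_{\ell,0}(nr)\,e_{\ell,\delta}(r)\,h\Big(\frac{\log b}L\Big).
\]
The condition on $b$ is automatic, since $b\mid n$. Fix $J$, and relax the conditions with $j>J$ to the single condition $\prod_{j>J}n_j\le\exp(L\sum_{j>J}1/q_j)$.

To bound the change, note that the weights $\prod_jd_{k/q_j}(n_j)/d_k(n)$ form a probability distribution on the factorizations of $n$. Under it $v_p(n_j)$ has mean $v_p(n)/q_j$. So the probability that $n_j>e^{L/q_j}$ is at most
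\[
\frac1{q_j}\sum_pv_p(n)\min\Big(1,\frac{q_j\log p}L\Big).
\]
Also $\sum_{n\le T}d_k(n)K(n)v_p(n)\ll L^{k^2}/p$. To see this, majorize the cutoffs by a multiple of $(nab)^{-1/L}$. This gives an Euler product as in Lemma \ref{l4}, and inserting $v_p(n)$ multiplies its factor at $p$ by $O(1/p)$. Summing over $p\le T$, we find that the relaxation changes $\mathcal J$ by
\[
O\Big(L^{k^2}\sum_{j>J}\frac{\log q_j}{q_j}\Big).
\]

The relaxed sum has finitely many variables, the product $\prod_{j>J}n_j$ counting as one variable with parameter $\sum_{j>J}w_j$. Its limiting transform is
\[
s^{-\ell^2}\prod_js_j^{-\lambda w_j}(s_j+s')^{-\mu w_j}.
\]
Thus in the limit $\log n_j/L=x_j+y_j$ and $\log b/L=\sum y_j$, where $(x_j,y_j)$ carries the measure
\[
\frac{x_j^{\lambda w_j-1}y_j^{\mu w_j-1}}{\Gamma(\lambda w_j)\Gamma(\mu w_j)}\,dx_j\,dy_j.
\]
On the triangle $x_j+y_j\le1/q_j$ this has mass $\Pi_j$, and the mean of $y_j$ there is $\mu w_j/(q_j(w_j+1))$. We apply Jensen's inequality to the convex function $h$, and then let $J\to\infty$. The mass of the combined variable tends to $1$, and we get
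\[
|\mathcal J|\ge(1+o(1))\,a_kL^{k^2}\,h(\bar v)\prod_{j\ge0}\Pi_j.
\]
Inserting these estimates in \eqref{holder} and letting $\eps\to0$, we conclude that
\begin{equation}\label{large}
\m(k)^\lambda\ge\frac{2(d+1)}{d+2}\Big(1+\frac2d\Big)^{-d}\,\frac{\Gamma(d+1)}{\bar v^{\,d}}\prod_{j\ge0}\Pi_j.
\end{equation}

It remains to estimate the right side. Since $d\log(1+2/d)\le2-2/(d+2)$, the first two factors have product at least $2e^{-2}$. With $S=\sum w_j/(w_j+1)$ we have $\bar v=\mu(\mu-S/k^2)$, so that $\bar v^{-d}\ge\mu^{-2d}e^{\mu S}$. Put
\[
R(w)=\log\Gamma(w+1)+w-w\log w,\qquad\omega(w)=R(w)-\frac w{2(w+1)}.
\]
We apply Stirling's bounds $0\le R(w)-\frac12\log(2\pi w)\le1/(12w)$ at $k^2$, $d$, $\ell^2\ge4$ and $w_1\ge8$. Then \eqref{large} yields
\begin{equation}\label{final}
\lambda\log\frac{\m(k)\Gamma(k^2+1)}2\ge\Lambda-\sum_{j\ge2}\omega(w_j),
\end{equation}
where
\[
\Lambda=\ell^2\log\frac1\lambda+\lambda\log\big(k\sqrt{\pi/2}\big)+\log\frac\mu\ell+\frac{8\mu}9-1.911.
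\]

The function $\omega$ is concave, because $\psi'(w+1)\le1/(w+\frac12)$. It is increasing, because $\omega'\to0$ at infinity. Its tangents at $\frac15$, $1$ and $4$ give
\[
\omega(w)\le\min(0.16+w,\ 0.453+0.3w,\ 0.834+0.1w).
\]
Let $\tau=k/2-\ell\in[0,1)$. Then $w_2\le k\tau$, $w_3\le\frac76\tau^2$, $w_4\le\frac1{36}$, and $w_{j+1}\le w_j/1806$ for $j\ge4$. As $\omega(\frac1{36})<0.0985$ and $\omega(w)\le w\log(e/w)$ for $w\le1$, we have $\sum_{j\ge4}\omega(w_j)<0.1$. So the sum in \eqref{final} is at most each of
\[
\Sigma_1=0.713+0.3k\tau+\tfrac76\tau^2,\qquad\Sigma_2=1.387+0.1k\tau+0.35\tau^2.
\]

If $\ell=2$, then $\Lambda$ is concave in $k\in[4,6]$, while $\Sigma_1$ and $\Sigma_2$ are convex. At $k=4,5,6$, $\Lambda$ exceeds $0.72$, $1.81$, $2.64$ respectively. At $k=4,5$, $\Sigma_1$ is at most $0.713$, $1.76$. At $k=5,6$, $\Sigma_2$ is at most $1.73$, $2.34$. Hence $\Lambda>\Sigma_1$ on $[4,5]$ and $\Lambda>\Sigma_2$ on $[5,6]$.

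If $\ell\ge3$, then
\[
\Lambda\ge\ell^2\log2-\log(2\ell)-1.47>1.94+0.2\ell\ge\Sigma_2.
\]
So the right side of \eqref{final} is always positive, which proves the first assertion.

Finally, $\sum_{j\ge2}\omega(w_j)\ll\log k$, and $\lambda\log(1/\lambda)\ge\frac12\log2$ for $\frac13\le\lambda\le\frac12$. Dividing \eqref{final} by $\lambda$ gives
\[
\log\big(\m(k)\Gamma(k^2+1)\big)\ge\tfrac12k^2\log2-O(\log k),
\]
which is the second assertion.

\section{Remarks}

\noindent The argument of Conrey and Ghosh needs RH in order to continue $\zeta(s)^k$ to the right of the critical line. Here $s$ stays on the line, and the complex variable is the exponent, in which $|Z|^{k-z}$ is analytic wherever the zeros may lie. If $P_z$ were exactly $(\operatorname{sgn}Z)^n|Z|^z$, both \eqref{CS} and the interpolation would be equalities. The factor $L^{\alpha\beta}$ in $e_{\alpha,\beta}$ keeps the mean squares of order $L^{k^2}$ along both edges of the strip, and Lemma \ref{l4} shows that the arithmetic factor is $a_k$ at every step. All the loss therefore comes from truncating the polynomials.

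That truncation is what keeps us from the conjectured bound $\m(k)\ge g_k$. On the right edge alone we could allow $ab$ to be nearly $T$, but the twisted second moment on the left edge restricts us to $ab<T^{1/2}$. This is why our ratio falls to $2/3$ as $k$ increases to $2$, although it is close to $1$ just beyond. For large $k$ the gap is wider. The conjecture predicts a factor $k^{(1+o(1))k^2}$ in Theorem \ref{t2}, and we obtain only a factor exponential in $k^2$.

\end{document}
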